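\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\DD}{\mathbb D}
\newcommand{\h}{\mathfrak h}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\A}{\mathsf A}
\newcommand{\bE}{\mathbf E}
\newcommand{\bL}{\mathbf L}
\newcommand{\bC}{\mathbf C}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
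\def\<{\langle}\def\>{\rangle}

\title[The Nelson model on hyperbolic space]{Asymptotic completeness at all energies and couplings for the Nelson model on hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove asymptotic completeness for a quantum particle that moves on real hyperbolic space and is linearly coupled to a quantized Klein-Gordon field. The particle is not confined, and the Hamiltonian commutes with all isometries. There is no restriction on the energy, the coupling strength or the number of bosons, and there is no infrared cutoff. The corresponding Euclidean theorem of Dybalski and M\o ller is limited to energies below the two-boson threshold. The main step is to show that all mass shells, including the embedded ones, are analytic and non-stationary outside a closed countable set of energies. We also prove that the singular continuous spectrum is empty.
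\end{abstract}

\keywords{Nelson model, hyperbolic space, asymptotic completeness, embedded eigenvalues, Klein-Gordon field}
\subjclass[2020]{81U10, 81T10, 35P25, 43A85}
\maketitle

\section{Introduction}
This paper describes the long-time behavior of all states of a mobile quantum particle which emits and absorbs Klein-Gordon bosons in a space of constant negative curvature.

\subsection{Background on asymptotic completeness}
In the Nelson model \cite{Ne}, every state is expected to separate into a dressed particle and a number of free bosons. This property is called asymptotic completeness. The construction of asymptotic fields and scattering states goes back to H\o egh-Krohn \cite{HK} and Fr\"ohlich \cite{Fr}. The difficulty is to show that there are no other states.

For a confined particle and massive bosons, this was proved by Derezi\'nski-G\'erard \cite{DG}. Ammari \cite{Am} removed the ultraviolet cutoff, and Fr\"ohlich-Griesemer-Schlein \cite{FGS1} treated atoms below the ionization threshold.

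Much less is known when the particle moves freely. Fr\"ohlich-Griesemer-Schlein \cite{FGS2} proved completeness for massless bosons with an infrared cutoff, small coupling and a slow particle. G\'erard-M\o ller-Rasmussen \cite{GMR} treated the model truncated to at most one boson. For the full massive model on $\R^n$ at arbitrary coupling, Dybalski-M\o ller \cite{DM} proved completeness below the two-boson threshold, using the Mourre estimate of \cite{MR}. They left higher energies as an open problem.

Two obstacles appear above that threshold. First, the particle may recoil and catch a boson that it emitted earlier. Second, the dispersion relation of an outgoing dressed particle may be an embedded eigenvalue of the fiber Hamiltonians. Its critical values produce thresholds, and ordinary perturbation theory does not control them. Engelmann-M\o ller-Rasmussen \cite{EMR} addressed the second point for two-body dispersive systems.

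We solve the completeness problem at all energies when the underlying space is hyperbolic. Nelson models on static curved spacetimes were studied in \cite{GHPS,KL}, in connection with ground states and renormalization. We know of no earlier completeness theorem for an unconfined particle in that setting.

\subsection{Geometric setting and the Hamiltonian}
Let $n\geq2$ and $\rho=(n-1)/2$. Write $\Hn=G/K$, where $G=\mathrm{SO}_0(n,1)$ and $K$ fixes a point $o$. The group $G$ acts on $\h=L^2(\Hn)$ by $U(g)h=h(g^{-1}\,\cdot)$. The energy of one boson is
\[
\omega=\sqrt{-\Delta-\rho^2+\kappa^2},\qquad \kappa>0.
\]
Let $\F$ be the symmetric Fock space over $\h$, with vacuum $\Omega$, number operator $N$ and free Hamiltonian $H_f=d\Gamma(\omega)$. Fix a real, compactly supported charge density $\varphi\in L^2(\Hn)$ which is radial about $o$. Put $v=\omega^{-1/2}\varphi$ and $v_{go}=U(g)v$. For $\mu>0$, the Hamiltonian is
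\begin{equation}\label{eq:H}
H=-\mu(\Delta_x+\rho^2)+H_f+a(v_x)+a^*(v_x)\qquad\text{on }\cH=L^2(\Hn;\F).
\end{equation}
It commutes with the action $(g\psi)(x)=\Gamma(U(g))\psi(g^{-1}x)$ of $G$.

The role of total momentum is played by the irreducible unitary representations $(\pi,V_\pi)$ of $G$. The map
\begin{equation}\label{eq:LLP}
\psi\longmapsto\tilde\psi,\qquad \tilde\psi(g)=\Gamma(U(g))^{-1}\psi(go),
\end{equation}
identifies $\cH$ with the $K$-equivariant functions in $L^2(G;\F)$. Hence the Plancherel theorem gives
\[
\cH=\int^\oplus V_\pi\otimes\cH^\pi\,d\pi,\qquad \cH^\pi=(V_\pi^*\otimes\F)^K,\qquad H=\int^\oplus 1\otimes H^\pi\,d\pi .
\]
As in the Euclidean case, the space of dressed one-particle states is
\[
\cH_b=\int^\oplus V_\pi\otimes\cH_{pp}(H^\pi)\,d\pi .
\]
Let $\mathcal D$ be the space of vectors with bounded $H$-spectral support, and write $h_t=e^{-it\omega}h$.

\begin{theorem}[Asymptotic completeness]\label{thm:AC}
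Let $n\geq2$, and let $\mu$, $\kappa$ and $\varphi$ be as above. For $\psi\in\cH_b\cap\mathcal D$ and $h^1,\dots,h^j\in\h$, the limits
\[
W^\pm\big(\psi\otimes a^*(h^1)\cdots a^*(h^j)\Omega\big)=\lim_{t\to\pm\infty}e^{itH}a^*(h^1_t)\cdots a^*(h^j_t)e^{-itH}\psi
\]
exist. They define unitary operators $W^\pm$ from $\cH_b\otimes\F$ onto $\cH$, and
\[
HW^\pm=W^\pm\big(H|_{\cH_b}\otimes1+1\otimes H_f\big).
\]
In particular, the scattering operator $(W^+)^*W^-$ is unitary.
\end{theorem}

\begin{remark}
The charge $\varphi$ may be arbitrarily large, and its spherical transform need not vanish at the bottom of the spectrum. Nothing is assumed about embedded eigenvalues or threshold resonances. The choice $\kappa=\rho$ gives the minimally coupled massless field. By scaling, the theorem holds for every constant negative curvature.
\end{remark}

\begin{remark}
We keep the ultraviolet cutoff $\varphi$. Our proof does not apply in zero curvature, so it does not settle the Euclidean problem of \cite{DM}.
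\end{remark}

\subsection{Mass shells and the spectrum}
In the upper half-space model, let $D_f$ and $P_f$ be the generators on $\F$ of dilations and horizontal translations. For $\lambda\in\R$, set
\begin{equation}\label{eq:fiber}
H(\lambda)=\mu\big((D_f+\lambda)^2+|P_f|^2\big)+H_f+a(v)+a^*(v)\qquad\text{on }\F .
\end{equation}
This operator describes $H$ on horospherical plane waves of frequency $\lambda$. The mass shells form the set
\[
\Sigma=\{(\lambda,E)\in\R^2: E\text{ is an eigenvalue of }H(\lambda)\}.
\]

\begin{theorem}\label{thm:spec}
There is a closed countable set $\cZ_*\subset\R$ with the following properties.
\begin{enumerate}
\item Every $E\notin\cZ_*$ has a neighborhood $\cO$ such that $\Sigma\cap(\R\times\cO)$ is a finite union of graphs of real analytic functions with non-vanishing derivative. These eigenvalues have finite multiplicity.
\item The spectrum of $H$ is purely absolutely continuous outside $\cZ_*$.
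\end{enumerate}
Moreover, neither $H$ nor any $H(\lambda)$ has singular continuous spectrum.
\end{theorem}

The proof starts from an idea of Kunze-Stein \cite{KS}; see Wilson \cite{Wi} for the Lorentz groups. The principal series can be realized on a single Hilbert space so that the action of the affine subgroup does not depend on the spectral parameter. In this realization, $v_x$ is analytic in the boson energy \emph{uniformly in $x$}. We can then divide by the energy denominator, in the spirit of Agmon \cite{Ag}, without knowing how the particle moves. This controls the bosons whose energy stays away from $\kappa$.

The other bosons are almost at rest. To control them, we apply the same division to the dressed particle moving away from them. This needs analytic mass shells at lower energies. The resulting identities form a holomorphic semi-Fredholm system, which gives analytic mass shells at the current energy. An induction in steps of $\kappa$, as in \cite{DG}, closes the argument.

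Section~\ref{sec:prep} sets up the comoving frame. Section~\ref{sec:channel} contains the division argument, and Section~\ref{sec:tight} uses it to localize the boson cloud. Section~\ref{sec:shell} treats the mass shells. The two theorems are proved in Section~\ref{sec:main}.

\section{Preparation}\label{sec:prep}
All Hilbert spaces are separable, and inner products are linear in the second variable.

\subsection{The field on the upper half-space}
We identify $\Hn$ with the subgroup $S=\{(y,z):y\in\R^{n-1},\ z>0\}$ of $G$, where $(y,z)(y',z')=(y+zy',zz')$ and $o=(0,1)$. The volume form is $z^{-n}dy\,dz$, and
\begin{equation}\label{eq:Lap}
-\Delta-\rho^2=-(z\partial_z-\rho)^2-z^2\Delta_y .
\end{equation}
For a unitary representation $\tau$ of $S$ on a space $\cV$, write $\tau(0,e^t)=e^{itD_\tau}$ and $\tau(y,1)=e^{iy\cdot P_\tau}$. Then $e^{itD_\tau}P_\tau e^{-itD_\tau}=e^tP_\tau$. The operators $D_f,P_f$ correspond to $\tau=\Gamma(U)$.

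We call $\tau$ \emph{non-degenerate} if $\ker|P_\tau|=0$. In that case $s=\log|P_\tau|$ and $D_\tau$ satisfy the Weyl relations, and $\Theta=P_\tau/|P_\tau|$ commutes with both. By the Stone-von Neumann theorem,
\begin{equation}\label{eq:SvN}
\cV=L^2(\R_s)\otimes\cM,\qquad D_\tau=-i\partial_s,\qquad P_\tau=e^s\Theta .
\end{equation}
Here $\Theta$ acts on $\cM$, and so does every operator that commutes with $\tau$.

Let $\cG=L^2(\R^{n-1}_\xi)$ and $U_0(y,z)g(\xi)=e^{-iy\cdot\xi}z^\rho g(z\xi)$. Let $\cG_1$ be the Hilbert space of functions on $\{\xi\neq0\}$ with norm
\[
\|g\|_{\cG_1}^2=\big\|(|\xi|^{1/8}+|\xi|^{-1/8})g\big\|_{L^2}^2+\big\||\xi|\nabla g\big\|_{L^2}^2 .
\]
By Rellich's theorem, it embeds compactly in $\cG$.

\begin{proposition}\label{prop:KS}
There is a unitary identification $\h=L^2((\kappa,\infty),d\sigma;\cG)$ under which $\omega=\sigma$ and $U|_S=U_0$. For every $\sigma_0>\kappa$, the map $(\alpha,\sigma)\mapsto|\xi|^{i\alpha}v(\sigma)\in\cG_1$ extends holomorphically near $(0,\sigma_0)$. The spectral measure of $P_U$ in the vector $v$ has a bounded density.
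\end{proposition}

\begin{proof}
Let $\hat h(\xi,z)$ be the Fourier transform of $h$ in $y$. By the Plancherel theorem for the Kontorovich-Lebedev transform \cite{Ya}, the map
\[
h\longmapsto\frac{\sqrt{2\eta\sinh\pi\eta}}{\pi}\int_0^\infty K_{i\eta}(z|\xi|)\,z^{-\rho}\,\hat h(\xi,z)\,\frac{dz}z
\]
is unitary onto $L^2(\R_+,d\eta;\cG)$ and turns \eqref{eq:Lap} into $\eta^2$. A change of variables in $z$ shows that it turns $U|_S$ into $U_0$. We then pass to the variable $\sigma=\sqrt{\eta^2+\kappa^2}$.

The formula $K_{i\eta}(t)=\int_0^\infty e^{-t\cosh r}\cos(\eta r)\,dr$ gives
\[
|K_{i\eta}(t)|+|tK_{i\eta}'(t)|\lesssim t^{-1/8}e^{-t/2}\qquad\text{for }|\mathrm{Im}\,\eta|\leq1/8 .
\]
The functions $\hat\varphi(\xi,\cdot)$ and $\nabla_\xi\hat\varphi(\xi,\cdot)$ are supported in a fixed compact subset of $\R_+$ and are bounded in $L^2(dz)$, uniformly in $\xi$. Since $|\xi|^{-3/8}\in L^2_{loc}(\R^{n-1})$, holomorphy follows for $|\mathrm{Im}\,\alpha|<1/8$. Finally,
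\[
\int|v(\sigma)(\xi)|^2d\sigma\leq\kappa^{-1}\int|\hat\varphi(\xi,z)|^2z^{-n}dz\lesssim1.\qedhere
\]
\end{proof}

Put $\h_0=C_c^\infty((\kappa,\infty);\cG)$. Integrating by parts in $\sigma$, and then using density, we obtain
\begin{equation}\label{eq:decay}
\sup_x|\<v_x,h_t\>|=O(|t|^{-\infty})\quad(h\in\h_0),\qquad
\lim_{|t|\to\infty}\sup_{x\in S}|\<U(x)f,h_t\>|=0\quad(f,h\in\h).
\end{equation}

\subsection{Comoving Hamiltonians}
For any $\tau$, define on $\F\otimes\cV$
\[
H_\tau=H_\tau^0+a(v)+a^*(v),\qquad H_\tau^0=\mu\big((D_f+D_\tau)^2+|P_f+P_\tau|^2\big)+H_f .
\]
The sum of squares is defined by its quadratic form, and it commutes with $H_f$ and $N$. Thus $H_\tau$ is self-adjoint on $\Dom H_\tau^0$, and $H_\tau\geq E_*:=-\|\omega^{-1/2}v\|^2$.

The character $\tau(y,z)=z^{i\lambda}$ gives $H(\lambda)$, whose domain is independent of $\lambda$. The right regular representation has generators $-i(z\partial_z-\rho)$ and $-iz\nabla_y$, and it is non-degenerate. By \eqref{eq:Lap}, the restriction of \eqref{eq:LLP} to $S$ turns $H$ into the corresponding $H_\tau$. This is the hyperbolic form of the Lee-Low-Pines transformation \cite{LLP}.

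The commutator of $a(v)+a^*(v)$ with $(N+1)^l$ is bounded relative to $(N+1)^{l-1/2}$. Induction on $l$ gives the usual number estimates (compare \cite{DG}): for bounded real $E$, uniformly in $\tau$,
\begin{equation}\label{eq:number}
\big\|(N+1)^l(H_\tau^0+1)(H_\tau-E+i)^{-1}(N+1)^{-l}\big\|\leq C_l .
\end{equation}
In particular, $N^l(H_\tau+i)^{-l}$ is bounded.

Let $\A\psi=\sum_ia(f_i)\psi\otimes f_i$, where $(f_i)$ is an orthonormal basis of $\h$. The iterate $\A^j$ takes values in $\F\otimes\cV\otimes\h^{\otimes j}$, and $\|\A^j\psi\|\leq\|N^{j/2}\psi\|$. Put
\[
\tau_j=\tau\otimes U^{\otimes j},\qquad \omega^{(j)}=\omega_1+\dots+\omega_j .
\]
For $j\geq1$ the representation $\tau_j$ is non-degenerate, because $P_U$ is absolutely continuous. Since $\A^j$ intertwines $\Gamma(U)\otimes\tau$ with $\Gamma(U)\otimes\tau_j$, we have the pull-through formula
\begin{equation}\label{eq:pull}
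\A^jH_\tau=(H_{\tau_j}+\omega^{(j)})\A^j+B_j .
\end{equation}
Here $B_j\psi$ is the sum of the $j$ vectors obtained from $\A^{j-1}\psi$ by inserting $v$ as one of the $j$ factors, and $B_0=0$. By \eqref{eq:number}, the formula is valid on $(H_\tau+i)^{-1}\Dom N^j$.

Fix a smooth non-decreasing function $q$ with $q=0$ on $(-\infty,1]$ and $q=1$ on $[2,\infty)$. We use two cutoffs:
\[
q_R=q\big(d(o,\cdot)/R\big)\ \text{ on }\h,\qquad \zeta_R=q(-s/R)\ \text{ on }L^2(\R_s).
\]

\begin{lemma}\label{lem:comm}
Let $q_R$ act on one of the factors $\h$ of $\tau_j$. As $R\to\infty$, its commutators with $C_0$ functions of $\omega_i$, $D_{\tau_j}$, $P_{\tau_j}$ or $H_{\tau_j}$ tend to zero in norm.
\end{lemma}

\begin{proof}
The triangle inequality gives $\|U(g)q_RU(g)^{-1}-q_R\|\lesssim d(o,go)/R$. So the commutators of $q_R$ with the generators of $\tau_j$ are $O(1/R)$. Also $|\nabla q_R|\lesssim1/R$. Commuting $q_R$ through the quadratic forms, we find that its commutators with the resolvents of $H_{\tau_j}$ and $\Delta$ are $O(1/R)$. The Stone-Weierstrass theorem gives the result.
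\end{proof}

For non-degenerate $\tau$, let $H_\infty=H(D_\tau)$ be the Fourier multiplier in $s$ with symbol $H(\lambda)$. As forms on $\Dom H_\infty\times\Dom H_\tau$,
\begin{equation}\label{eq:V}
\zeta_RH_\tau-H_\infty\zeta_R=V_R:=\mu\big(2i(D_f+D_\tau)\zeta_R'-\zeta_R''+2P_f\cdot\Theta e^s\zeta_R+e^{2s}\zeta_R\big).
\end{equation}

\subsection{Quasimodes and regular energies}
Let $\bE$ be a self-adjoint operator on $\cV$ that commutes with $\tau$. A bounded sequence $u_\nu$ is a \emph{quasimode} of $H_\tau-\bE$ if
\[
f(H_\tau-\bE)u_\nu-f(0)u_\nu\to0\qquad\text{for all }f\in C_0(\R).
\]
It suffices to check this for $f(t)=(t+i)^{-1}$. A bounded sequence $u_\nu$ in $\mathcal A\otimes\mathcal B$ is \emph{tight in $\mathcal A$} if
\[
\lim_{l\to\infty}\limsup_{\nu\to\infty}\|(1-p_l)u_\nu\|=0
\]
for finite rank projections $p_l\uparrow1$ on $\mathcal A$. This does not depend on the choice of $p_l$.

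Let $H_\sharp$ be the operator $H_\tau$ on $\F\otimes L^2(\R)$ for which, in \eqref{eq:SvN}, $\cM=\mathbb C$ and $\Theta$ is a fixed unit vector. Since $v$ is radial, different unit vectors give operators that are conjugate under the action of $\mathrm O(n-1)$ on $\F$.

We say that an open interval $\cO$ is \emph{covered} if there are finitely many \emph{shells} $(\Lambda_m,e_m,\Phi_m)$, possibly none, such that:
\begin{itemize}
\item $e_m:\Lambda_m\to\cO$ is a real analytic diffeomorphism of open intervals;
\item $\Phi_m:\Lambda_m\to\Dom H(0)$ is real analytic, and $H(\lambda)\Phi_m(\lambda)=e_m(\lambda)\Phi_m(\lambda)$;
\item for every $\lambda\in\R$, the vectors $\Phi_m(\lambda)$ with $\lambda\in\Lambda_m$ form an orthonormal basis of the span of the eigenvectors of $H(\lambda)$ with eigenvalue in $\cO$.
\end{itemize}
An energy is \emph{regular} if it lies in a covered interval that contains no eigenvalue of $H_\sharp$. Let $\cZ$ be the set of energies that are not regular, and define the threshold set
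\[
\cT=\bigcup_{j\geq1}(\cZ+j\kappa).
\]
The set $\cZ$ is closed and contained in $[E_*,\infty)$, so $\cT$ is closed too. We shall prove in Section~\ref{sec:shell} that both are countable.

\section{The amplitude in a single channel}\label{sec:channel}
A \emph{channel} has a center $\sigma_0$ and a radius $\delta>0$, both independent of $\tau$. We write $\DD_l=\{\sigma\in\mathbb C:|\sigma-\sigma_0|<l\delta\}$ and $J_l=\DD_l\cap\R$. The channel provides a self-adjoint operator $H_1$ on a space $\cE$ and an $\cE$-valued amplitude $Y\psi$ such that
\begin{equation}\label{eq:channel}
(YH_\tau\psi)(\sigma)=(H_1+\sigma)(Y\psi)(\sigma)+b(\sigma)\psi\qquad\text{for a.e. }\sigma\in J_9 ,
\end{equation}
with $b$ holomorphic near $\overline{\DD}_{11}$. It also provides cutoffs $X_R$ on $L^2(J_1;\cE)$. There are two kinds.

\smallskip
\noindent{\bf Boson channels.} Let $\sigma_0>\kappa$. Using Proposition~\ref{prop:KS}, set
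\[
\cE=\F\otimes\cV\otimes\cG,\qquad H_1=H_{\tau\otimes U_0},\qquad Y=\A,\qquad b(\sigma)\psi=\psi\otimes v(\sigma),\qquad X_R=q_R .
\]
Then \eqref{eq:channel} is \eqref{eq:pull} with $j=1$. We take $\delta<(\sigma_0-\kappa)/11$ so small that the map in Proposition~\ref{prop:KS} is holomorphic near $\{0\}\times\overline\DD_{11}$.

\smallskip
\noindent{\bf Shell channels of order $j$.} Let $j\geq1$, or let $j=0$ and $\tau$ be non-degenerate. Let $\sigma_0$ lie in a covered interval $\cO$, and fix one of its shells. Use \eqref{eq:SvN} for $\tau_j$, and let a hat denote the Fourier transform in $s$. Set
\[
\cE=\cM,\qquad H_1=\omega^{(j)},\qquad (Y\psi)(\sigma)=\big\<\Phi_m(\ell),\widehat{\zeta_1\A^j\psi}(\ell)\big\>_\F,\qquad \ell=e_m^{-1}(\sigma).
\]
For $w\in L^2(J_1;\cM)$, extend $w\circ e_m$ by zero, and let $X_Rw$ be its inverse Fourier transform multiplied by $\zeta_R$.

By \eqref{eq:pull} and \eqref{eq:V}, equation \eqref{eq:channel} holds, with $b(\sigma)\psi$ equal to the pairing of $\Phi_m(\ell)$ with the Fourier transform of $V_1\A^j\psi+\zeta_1B_j\psi$. Moving $D_f+\ell$ and $P_f$ onto $\Phi_m(\ell)$, we get a finite sum
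\begin{equation}\label{eq:b}
b(\sigma)\psi=\sum_i\big\<\Psi_i(\bar\ell),\widehat{Z_i\psi}(\ell)\big\>_\F,\qquad \|e^{|s|/4}Z_i\psi\|\lesssim\|(N+1)^{j/2}\psi\| ,
\end{equation}
where the $\Psi_i$ are analytic. For the terms coming from $V_1$, the bound is clear. For $\zeta_1B_j$, note that $e^{|s|/4}\zeta_1\leq|P_{\tau_j}|^{-1/4}$. Diagonalize the momentum of all factors except the inserted $v$. The bound then follows from the last assertion of Proposition~\ref{prop:KS}, which gives
\[
\sup_{\xi'\in\R^{n-1}}\big\||P_U+\xi'|^{-1/4}v\big\|<\infty .
\]
We take $\delta$ so small that $\overline J_{11}\subset\cO$, that $e_m^{-1}$ and $\Phi_m\circ e_m^{-1}$ are holomorphic near $\overline\DD_{11}$, and that $|\mathrm{Im}\,e_m^{-1}|<1/8$ there.

\smallskip
A sequence $u_\nu$ is \emph{confined} in a channel if
\[
\lim_{R\to\infty}\limsup_{\nu\to\infty}\|X_R1_{J_1}Yu_\nu\|=0 .
\]

Let $I$ be a compact interval with $|I|\leq2\delta$. By \eqref{eq:number}, $Y$ and $b(\sigma)$ are bounded on $\Ran1_I(H_\tau)$. For $\psi$ in this space, write $\psi_t=e^{-itH_\tau}\psi$. The weak limit
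\[
Y^+\psi=\operatorname*{w-lim}_{t\to+\infty}e^{it(H_1+\sigma)}Y\psi_t\qquad\text{in }L^2(J_8;\cE)
\]
exists. Indeed, the time derivative is $-ie^{it(H_1+\sigma)}b(\sigma)\psi_t$, and its integral against a function in $C_c^\infty(J_8)$ is $O(t^{-\infty})$. The bounded operator $Y^+$ intertwines $H_\tau$ with the absolutely continuous operator $H_1+\sigma$. Therefore
\begin{equation}\label{eq:sing}
Y^+\psi=0\qquad\text{if $\psi$ lies in the singular subspace of $H_\tau$.}
\end{equation}

\begin{proposition}\label{prop:channel}
There is a bounded operator $Q:\Ran1_I(H_\tau)\to L^2(J_1;\cE)$ such that $\|X_RQ\|\to0$ as $R\to\infty$, and
\[
Y^+\psi=0\quad\Longrightarrow\quad\lim_{t\to+\infty}\|1_{J_1}Y\psi_t-Q\psi_t\|=0 .
\]
In particular, a bounded sequence of eigenvectors of $H_\tau$ with eigenvalues in $I$ is confined in the channel.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:channel}}
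We deduce the proposition from an abstract division lemma.

\begin{lemma}\label{lem:div}
Let $T$ be a self-adjoint operator on a space $\cX$ with spectrum in $[E_0-\delta,E_0+\delta]$, and let $H_1$ be self-adjoint on $\cE$. Let $b(\sigma)=\sum_lb_l(\sigma-\sigma_0)^l$ be a holomorphic map from $\DD_{10}$ to $B(\cX,\cE)$. There are $\gamma\in B(\cX,\cE)$ and $Q:\DD_3\to B(\cX,\cE)$ with the following properties.
\begin{itemize}
\item[(a)] $Q$ is a uniform limit of finite sums of terms $\sigma^pf(H_1)b_lT^{p'}$ with $f\in C_0(\R)$.
\item[(b)] $Q(\sigma)T-(H_1+\sigma)Q(\sigma)=b(\sigma)-\gamma$.
\item[(c)] Let $\psi_t=e^{-itT}\psi$, and let $w_t$ be a bounded solution in $L^2(J_8;\cE)$ of
\[
i\partial_tw_t=(H_1+\sigma)w_t+b(\sigma)\psi_t .
\]
If $e^{it(H_1+\sigma)}w_t\to0$ weakly as $t\to+\infty$, then $\gamma\psi_t\in L^2(\R_+;\cE)$, and $w_t-Q\psi_t\to0$ in $L^2(J_3;\cE)$.
\end{itemize}
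\end{lemma}

Apply the lemma with $\cX=\Ran1_I(H_\tau)$, $T=H_\tau$ and $w_t=Y\psi_t$. It remains to check that
\begin{equation}\label{eq:XQ}
\|X_R1_{J_1}Q\|\to0,
\end{equation}
and it suffices to do so for a single term in (a).

In a shell channel, such a term is the tensor product of the fixed function $1_{J_1}\sigma^p$ with a bounded operator. Thus \eqref{eq:XQ} holds for any bounded $b_l$.

In a boson channel, Lemma~\ref{lem:comm} lets us move $q_R$ past $f(H_1)$. The map $g\mapsto1_{J_1}\sigma^pg$ from $\cG_1$ to $\h$ is compact, and $q_R\to0$ strongly. Thus \eqref{eq:XQ} holds whenever the $b_l$ are bounded into $\F\otimes\cV\otimes\cG_1$, as they are here.

For an eigenvector, \eqref{eq:sing} and (c) give $1_{J_1}Y\psi=Q\psi$. This proves the last assertion.\qed

\subsection{Proof of Lemma~\ref{lem:div}}
After shifting $T$, $H_1$ and $\sigma$, we may assume that $E_0=\sigma_0=0$. Let $\chi=\chi(H_1)$ be a continuous cutoff, equal to $1$ on $[-5\delta,5\delta]$ and supported in $[-6\delta,6\delta]$. On operators $Z$ with values in $\Ran1_{[-6\delta,6\delta]}(H_1)$, the map $\mathcal LZ=ZT-H_1Z$ has norm at most $7\delta$. Define
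\begin{gather*}
\gamma=\sum_l\mathcal L^l(\chi b_l),\qquad Q_0(\sigma)=-\sum_l\sum_{p+p'=l-1}\sigma^p\mathcal L^{p'}(\chi b_l),\\
Q_1(\sigma)=-\sum_{p\geq0}H_1^{-p-1}(1-\chi)b(\sigma)(T-\sigma)^p .
\end{gather*}
Since $\|b_l\|\lesssim(9\delta)^{-l}$, the first series converges, the second converges uniformly on $\DD_8$, and the third converges uniformly on $\DD_3$. Telescoping gives
\[
Q_0T-(H_1+\sigma)Q_0=\chi b-\gamma,\qquad Q_1T-(H_1+\sigma)Q_1=(1-\chi)b .
\]
So $Q=Q_0+Q_1$ satisfies (a) and (b).

We turn to (c). Since $Q_0$ and $Q_1$ are smooth in $\sigma$, the functions $e^{it(H_1+\sigma)}Q_i\psi_t$ tend weakly to zero. On $J_3$, the function $e^{it(H_1+\sigma)}((1-\chi)w_t-Q_1\psi_t)$ is independent of $t$. It tends weakly to zero, so it vanishes.

On $J_8$, the function $\tilde w_t=e^{it(H_1+\sigma)}(\chi w_t-Q_0\psi_t)$ tends weakly to zero and satisfies
\[
\partial_t\tilde w_t=-ie^{it\sigma}g(t),\qquad g(t)=e^{itH_1}\gamma e^{-itT}\psi .
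\]
The function $g$ is bounded, and its Fourier transform is supported in $[-7\delta,7\delta]$. Choose $\theta\in C_c^\infty(J_8)$ equal to $1$ near this interval. Put
\[
\hat\theta(r)=\int e^{-ir\sigma}\theta(\sigma)\,d\sigma,\qquad F_t(r)=\int e^{-ir\sigma}\theta(\sigma)\tilde w_t(\sigma)\,d\sigma .
\]
For fixed $r$, we have $F_t(r)\to0$ weakly. Integrating from $t$ to infinity gives
\begin{equation}\label{eq:WH}
F_t(r)=i\int_t^\infty\hat\theta(r-t')g(t')\,dt' .
\end{equation}
Since $\hat\theta*g=2\pi g$, it follows that $F_0(r)=2\pi ig(r)+O(\<r\>^{-2})$ for $r>0$. But $F_0\in L^2(\R;\cE)$ by Plancherel's theorem. Hence $g\in L^2(\R_+;\cE)$, which is the first claim. Now \eqref{eq:WH} and Young's inequality give $\|\theta\tilde w_t\|\lesssim\|g\|_{L^2(t,\infty)}\to0$, which is the second.\qed

\section{Localization of the boson cloud}\label{sec:tight}
We now show that, away from $\cT$, finitely many channels detect every boson that is far from the particle.

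\begin{proposition}\label{prop:tight}
Let $E_0\notin\cT$. There are an integer $k\geq1$, a finite family $\mathcal C$ of boson channels and of shell channels of orders $1\leq j<k$, and a compact interval $I$ centered at $E_0$, with $0<|I|\leq2\delta$ for each channel, such that the following holds.

Let $\tau$ be arbitrary, and let $\bE$ have spectrum in $I$. Let $u_\nu$ be a quasimode of $H_\tau-\bE$ with $\sup_\nu\|N^ku_\nu\|<\infty$. If $u_\nu$ is confined in every channel of $\mathcal C$, then it is tight in $\F$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:tight}}
Slow bosons will be handled by the next lemma.

\begin{lemma}\label{lem:half}
Let $\tau$ be non-degenerate, and let $\bE$ have spectrum in a compact subinterval $I'$ of a covered interval $\cO$. Let $\theta\in C_c(\cO)$ be real and equal to $1$ on $I'$, and set
\[
\Pi_mw=\theta(e_m(D_\tau))\,\<\Phi_m(D_\tau),w\>_\F .
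\]
Suppose that $w_\nu$ is a quasimode of $H_\tau-\bE$ which is tight in $\F$, and that
\begin{equation}\label{eq:noescape}
\lim_{R\to\infty}\limsup_{\nu\to\infty}\|\zeta_R\Pi_mw_\nu\|=0\qquad\text{for all }m.
\end{equation}
Then $w_\nu$ is tight in $\F\otimes L^2(\R_s)$. If $I'$ contains no eigenvalue of $H_\sharp$, then $w_\nu\to0$.
\end{lemma}

The commutator of $\zeta_R$ with a continuous, compactly supported function of $-i\partial_s$ tends to zero in norm. Also $\zeta_R\zeta_1=\zeta_R$ for $R\geq2$. Hence, if $\theta$ is supported in $J_1$ and $\A^ju_\nu$ is bounded, then
\begin{equation}\label{eq:transfer}
\text{confinement of $u_\nu$ in the shell channels of order $j$ implies \eqref{eq:noescape} for $\A^ju_\nu$.}
\end{equation}

\noindent{\bf Step 1: Choice of the channels.}
Choose $k\geq1$ with $E_*+k\kappa\geq E_0+1$. For $1\leq j<k$, the energy $E_0-j\kappa$ is regular. We put into $\mathcal C$ the channels of order $j$ centered at $E_0-j\kappa$, one for each shell. We give them a common radius $\delta_0\leq1$, so small that each interval $[E_0-j\kappa-\delta_0,E_0-j\kappa+\delta_0]$ lies in a covered interval without eigenvalues of $H_\sharp$.

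Let $\epsilon=\delta_0/(4k)$. We add finitely many boson channels whose intervals $J_1$ cover $[\kappa+\epsilon,E_0+1-E_*]$. Finally, we choose $I$ with $|I|\leq\delta_0/2$ and $|I|\leq2\delta$ for all these channels.

\smallskip
\noindent{\bf Step 2: A criterion for tightness.}
Let $w_\nu$ be a quasimode of some $H_{\tau'}-\bE'$, with $\bE'$ bounded. We claim that $w_\nu$ is tight in $\F$ if $q_{R_\nu}\A w_\nu\to0$ for every sequence $R_\nu\to\infty$. Let $1_R$ be the indicator function of the ball of radius $2R$ about $o$. Then
\[
\|(1-\Gamma(1_R))w_\nu\|^2\leq\<w_\nu,d\Gamma(1-1_R)w_\nu\>\leq\|q_R\A w_\nu\|^2 .
\]
Moreover, $w_\nu=(H_f+1)^{-1}w_\nu'+o(1)$ with $w_\nu'$ bounded, and $\Gamma(1_R)(H_f+1)^{-1}$ is compact on $\F$. The claim follows.

It therefore suffices to prove the case $j=1$ of the statement
\begin{equation}\label{eq:Pj}
w_\nu:=q_{R_\nu}^{\otimes j}\A^ju_\nu\to0\qquad\text{for every sequence }R_\nu\to\infty .
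\end{equation}
We prove it by descending induction, starting from $j=k$.

\smallskip
\noindent{\bf Step 3: All distant bosons are slow.}
Let $1\leq j\leq k$. Put $\cR=i(H_\tau-\bE+i)^{-1}$ and $\cR_j=i(H_{\tau_j}+\omega^{(j)}-\bE+i)^{-1}$. By \eqref{eq:pull},
\[
\cR_j\A^ju_\nu=\A^j\cR u_\nu-i\cR_jB_j\cR u_\nu .
\]
The sequence $\cR u_\nu-u_\nu$ tends to zero and is bounded in $\Dom N^k$. By interpolation, $\A^j(\cR u_\nu-u_\nu)\to0$. Next, $q_{R_\nu}^{\otimes j}B_j\cR u_\nu\to0$ because $q_Rv\to0$. Finally, $\cR_j$ is a $C_0$ function of the commuting operators $H_{\tau_j},\omega_1,\dots,\omega_j,\bE$, so $[q_R^{\otimes j},\cR_j]\to0$ by Lemma~\ref{lem:comm}. Hence $w_\nu$ is a quasimode of $H_{\tau_j}+\omega^{(j)}-\bE$.

For $j=k$, this operator is bounded below by $1/2$, and \eqref{eq:Pj} follows. For general $j$, the same argument shows that the part of $w_\nu$ where some $\omega_i$ exceeds $E_0+1-E_*$ tends to zero.

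Now let $f\in C_c(J_1)$ for one of the boson channels. Confinement and Lemma~\ref{lem:comm} give $f(\omega)q_{R_\nu}\A u_\nu\to0$. Applying $\A^{j-1}$ and interpolating as before, we get $f(\omega_1)w_\nu\to0$. By symmetry, $w_\nu$ lies, up to $o(1)$, in the subspace where all $\omega_i\leq\kappa+\epsilon$.

On that subspace, $\bE-\omega^{(j)}$ has spectrum in
\[
I'=[E_0-j\kappa-\delta_0/2,\ E_0-j\kappa+\delta_0/2].
\]
Let $\bE'$ be obtained by applying to $\bE-\omega^{(j)}$ the nearest point map from $\R$ onto $I'$. Then $w_\nu$ is a quasimode of $H_{\tau_j}-\bE'$.

\smallskip
\noindent{\bf Step 4: The induction step.}
Let $1\leq j<k$, and assume \eqref{eq:Pj} for $j+1$. Since $q_R$ decreases in $R$, we get $q_{R_\nu'}\A w_\nu\to0$ for every sequence $R_\nu'\to\infty$. By Step 2, $w_\nu$ is tight in $\F$.

For fixed $R$, the cutoff $\zeta_R$ is a $C_0$ function of $P_{\tau_j}$. The operator $\Pi_m$ is a norm limit of finite sums of terms $f(D_{\tau_j})\<\Psi,\cdot\>_\F$, with $f\in C_0$ and $\Psi\in\F$. By Lemma~\ref{lem:comm},
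\[
\zeta_R\Pi_mw_\nu=q_{R_\nu}^{\otimes j}\,\zeta_R\Pi_m\A^ju_\nu+o(1)\qquad\text{as }\nu\to\infty .
\]
So \eqref{eq:transfer} gives \eqref{eq:noescape} for $w_\nu$, and Lemma~\ref{lem:half} gives $w_\nu\to0$.\qed

\subsection{Proof of Lemma~\ref{lem:half}}
We have $w_\nu=(H_\tau^0+1)^{-1}w_\nu'+o(1)$ with $w_\nu'$ bounded. Let $p$ be a finite rank projection on $\F$. Then
\[
\big\|p\,1_{s>R}\<P_f+e^s\Theta\>^{-1}\big\|\to0\qquad\text{as }R\to\infty,
\]
and $p\,1_{|s|\leq R}\<D_f+D_\tau\>^{-1}$ is compact on $\F\otimes L^2(\R)$. For the first assertion, it is therefore enough to show that $\tilde w_\nu=\zeta_{R_\nu}w_\nu\to0$ whenever $R_\nu\to\infty$.

The operator in \eqref{eq:V} satisfies $\|(H_\infty+i)^{-1}V_R\|\lesssim1/R$. Thus $\tilde w_\nu$ is a quasimode of $H_\infty-\bE$. It is tight in $\F$, and $\Pi_m\tilde w_\nu\to0$ by \eqref{eq:noescape}.

Write $\sum_m\Pi_m^*\Pi_m=\Pi(D_\tau)$. The symbol $\Pi(\lambda)$ is continuous and compactly supported. It is the identity on $\ker(H(\lambda)-E)$ for $E\in I'$. Put $f_\epsilon(t)=(1+t^2/\epsilon^2)^{-1}$, and consider on $\R\times I'$ the functions
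\[
(\lambda,E)\longmapsto\big\|f_\epsilon(H(\lambda)-E)(1-\Pi(\lambda))p\big\| .
\]
They are continuous, and they decrease pointwise to zero as $\epsilon\downarrow0$. They vanish as $|\lambda|\to\infty$, because $(H(\lambda)+i)^{-1}\<D_f+\lambda\>$ is uniformly bounded and $\<D_f+\lambda\>^{-1}\to0$ strongly. By Dini's theorem, their suprema $c_\epsilon(p)$ tend to zero. On the other hand,
\[
\|\tilde w_\nu\|^2=\big\<\tilde w_\nu,(1-\Pi(D_\tau))f_\epsilon(H_\infty-\bE)\tilde w_\nu\big\>+o(1)
\lesssim\|(1-p)\tilde w_\nu\|+c_\epsilon(p)+o(1).
\]
Letting $\nu\to\infty$, then $\epsilon\to0$, and then $p\uparrow1$, we obtain $\tilde w_\nu\to0$.

For the second assertion, diagonalize the commuting operators $\Theta$ and $\bE$ on $\cM$. The fibers of $H_\tau-\bE$ have the form $O^{-1}(H_\sharp-E)O$, where $E\in I'$ and $O\in\mathrm O(n-1)$ acts on $\F$. Let $p'$ be a finite rank projection on $\F\otimes L^2(\R)$. Since $I'$ contains no eigenvalue of $H_\sharp$, Dini's theorem gives
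\[
\sup_{O,E}\|f_\epsilon(H_\sharp-E)Op'\|\to0\qquad\text{as }\epsilon\to0 .
\]
Hence $p'w_\nu=p'f_\epsilon(H_\tau-\bE)w_\nu+o(1)$ tends to zero. Tightness then gives $w_\nu\to0$.\qed

\section{Analyticity of the mass shells}\label{sec:shell}
The goal of this section is the following.

\begin{proposition}\label{prop:count}
The sets $\cZ$ and $\cT$ are countable.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:count}}
Put $\cR(\lambda,E)=i(H(\lambda)-E+i)^{-1}$, so that the eigenvalue equation reads $(1-\cR)\psi=0$. At an embedded eigenvalue, this equation is not Fredholm. We supplement it with the channel identities.

\begin{lemma}\label{lem:Fred}
Let $\lambda_0\in\R$ and $E_0\notin\cT$. Near $(\lambda_0,E_0)$ in $\mathbb C^2$, there is a holomorphic family of bounded operators $\bL(\lambda,E):\F\to\F\oplus\mathcal Y$, with $\mathcal Y$ a Hilbert space, such that:
\begin{enumerate}
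\item the first component of $\bL$ is $1-\cR$;
\item $\ker\bL(\lambda,E)=\ker(H(\lambda)-E)$ for real $(\lambda,E)$;
\item $\bL(\lambda_0,E_0)$ has finite dimensional kernel and closed range.
\end{enumerate}
\end{lemma}

\noindent{\bf Step 1: The local structure of $\Sigma$.}
Let $(\lambda_0,E_0)\in\Sigma$ with $E_0\notin\cT$. Let $\mathcal N$ be the eigenspace, and let $r=\dim\mathcal N<\infty$. By the lemma, an eigenvector $\psi$ at a nearby point $(\lambda,E)$ satisfies
\begin{equation}\label{eq:dist}
\operatorname{dist}(\psi,\mathcal N)\lesssim(|\lambda-\lambda_0|+|E-E_0|)\|\psi\| .
\end{equation}
No orthonormal family of $r+1$ vectors can be this close to $\mathcal N$. So, in a small rectangle about $(\lambda_0,E_0)$, the eigenvalues of each $H(\lambda)$ have total multiplicity at most $r$.

Suppose that $(\lambda_0,E_0)$ is a limit of other points $(\lambda_l,E_l)\in\Sigma$ with the same multiplicity $r$. Then $\lambda_l\neq\lambda_0$ for large $l$. Fix $\Phi\in\mathcal N\setminus\{0\}$. By \eqref{eq:dist}, the eigenspace at $(\lambda_l,E_l)$ projects bijectively onto $\mathcal N$. It therefore contains a vector $\Phi+w_l$ with $w_l\perp\mathcal N$ and $w_l\to0$.

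Consider the map $(E,w)\mapsto\bL(\lambda,E)(\Phi+w)$ on $\mathbb C\times\mathcal N^\perp$. Its differential at $(\lambda_0,E_0,0)$ is
\[
(\dot E,\dot w)\longmapsto\dot E\,(\partial_E\bL)\Phi+\bL\dot w .
\]
Pairing the first component with $\Phi$ gives $i\dot E\|\Phi\|^2$. Together with (3), this shows that the differential is bounded below. Let $M$ be a bounded left inverse.

By the implicit function theorem, the equation $M\bL(\lambda,E)(\Phi+w)=0$ has a locally unique solution $(e(\lambda),w(\lambda))$, which is holomorphic in $\lambda$. It equals $(E_l,w_l)$ at $\lambda_l$. The identity theorem now shows that $\bL(\lambda,e(\lambda))(\Phi+w(\lambda))=0$ for all $\lambda$ near $\lambda_0$. It also shows that $e$ is real on the real axis and is independent of $\Phi$.

Let $\Phi$ run through a basis of $\mathcal N$, and apply the Gram-Schmidt process. We obtain $r$ orthonormal eigenvectors of $H(\lambda)$ with eigenvalue $e(\lambda)$. They are real analytic with values in $\Dom H(0)$, since they are fixed by $\cR$. By the bound on the total multiplicity, $\Sigma$ coincides with the graph of $e$ near $(\lambda_0,E_0)$.

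Call such a point \emph{good} if $e'(\lambda_0)\neq0$. For each $r$, only countably many points of multiplicity $r$ are isolated among the points of that multiplicity. All other points of $\Sigma$ with $E\notin\cT$ are covered by countably many analytic graphs as above, and each graph has countably many critical values. So there is a countable set $\cZ_1$ such that every point of $\Sigma$ with $E\notin\cT\cup\cZ_1$ is good.

\smallskip
\noindent{\bf Step 2: Covered intervals.}
Let $E_0\notin\cT\cup\cZ_1$, and take $I$ and $\mathcal C$ from Proposition~\ref{prop:tight}. We claim that $\Sigma\cap(\R\times I)$ is compact. Let $\psi_\nu$ be unit eigenvectors at points $(\lambda_\nu,E_\nu)$ of this set. On $\cV=\ell^2$, let $\tau$ be the direct sum of the characters $z^{i\lambda_\nu}$, and let $\bE=\operatorname{diag}(E_\nu)$. Placing $\psi_\nu$ in the $\nu$-th summand gives a sequence of eigenvectors of $H_\tau$.

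By Propositions~\ref{prop:channel} and~\ref{prop:tight}, this sequence is tight in $\F$. That is, $\psi_\nu$ is precompact. Since $(H(\lambda)+i)^{-1}\to0$ strongly as $|\lambda|\to\infty$, the $\lambda_\nu$ are bounded. Passing to a subsequence proves the claim.

It follows that $\Sigma$ has only finitely many points with $E=E_0$. Their graphs exhaust $\Sigma\cap(\R\times\cO)$ for a small open interval $\cO\ni E_0$. Thus $\cO$ is covered.

\smallskip
\noindent{\bf Step 3: The eigenvalues of $H_\sharp$.}
Suppose that $H_\sharp$ has distinct eigenvalues converging to this $E_0$, with orthonormal eigenvectors $u_\nu$. Then $u_\nu$ is a quasimode of $H_\sharp-E_0$. By Proposition~\ref{prop:channel}, it is confined in the channels of $\mathcal C$, and also in the shell channels of order $0$ centered at $E_0$. Proposition~\ref{prop:tight}, \eqref{eq:transfer} and Lemma~\ref{lem:half} show that $u_\nu$ is precompact in $\F\otimes L^2(\R)$. This is impossible.

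So $E_0$ is regular unless it is itself an eigenvalue of $H_\sharp$. We have proved that
\[
\cZ\subset\bigcup_{j\geq1}(\cZ+j\kappa)\ \cup\ \cZ_1\ \cup\ \{\text{eigenvalues of }H_\sharp\}.
\]
The last two sets are countable, and $\cZ\subset[E_*,\infty)$. By induction on $l$, the set $\cZ\cap(-\infty,E_*+l\kappa)$ is countable for every $l$.\qed

\subsection{Proof of Lemma~\ref{lem:Fred}}
Take $k$ and $\mathcal C$ from Proposition~\ref{prop:tight}, and write $\lambda=\lambda_0+\alpha$ and $E=E_0+\beta$. For each channel of $\mathcal C$, we construct a holomorphic family of bounded operators $\bC(\lambda,E)$ from $\Dom N^k$ to a Hilbert space, with two properties:
\begin{itemize}
\item[(A)] for real $(\lambda,E)$, it annihilates $\ker(H(\lambda)-E)$;
\item[(B)] if $u_\nu$ is bounded in $\Dom N^k$ and $\bC(\lambda_0,E_0)u_\nu\to0$, then $u_\nu$ is confined in the channel.
\end{itemize}
Given these families, set
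\[
\bL\psi=\big(\psi-\cR\psi,\ (\bC\cR^k\psi)_{\mathcal C}\big).
\]
The difference $H(\lambda)-H(\lambda_0)$ commutes with $N$ and is $H(\lambda_0)$-bounded, with bound $O(|\alpha|)$. By \eqref{eq:number} and a Neumann series, $\cR^k:\F\to\Dom N^k$ is holomorphic. Hence $\bL$ is holomorphic, and (1) and (2) hold.

Suppose that $\psi_\nu$ is bounded and $\bL(\lambda_0,E_0)\psi_\nu\to0$. By (B), the sequence $u_\nu=\cR^k\psi_\nu=\psi_\nu+o(1)$ satisfies the hypotheses of Proposition~\ref{prop:tight}, with $\cV=\mathbb C$. So $\psi_\nu$ is precompact, and (3) follows.

It remains to construct $\bC$. Let $\cE,H_1,Y,b$ refer to the character $z^{i\lambda_0}$. For real $\alpha$, we have $e^{-i\alpha s}(-i\partial_s)e^{i\alpha s}=-i\partial_s+\alpha$. After multiplication by $e^{i\alpha s}$, equation \eqref{eq:channel} for the character $z^{i\lambda}$ therefore becomes
\[
Y_\alpha H(\lambda)=(H_1+\sigma)Y_\alpha+b_\alpha(\sigma).
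\]
In a boson channel, $s=\log|\xi|$, $Y_\alpha=e^{i\alpha s}\A$ and $b_\alpha(\sigma)\psi=\psi\otimes e^{i\alpha s}v(\sigma)$. In a shell channel, $Y_\alpha$ and $b_\alpha$ are obtained from $Y$ and \eqref{eq:b} by evaluating the Fourier transforms at $\ell-\alpha$.

Let $\cX$ be the Hilbert space of square integrable holomorphic functions on $\DD_{10}$, with values in $\F\otimes\cG_1$ for a boson channel and in $\cM$ for a shell channel. By Proposition~\ref{prop:KS} and \eqref{eq:b}, the operator
\[
F:\Dom N^k\to\cX,\qquad (F\psi)(\sigma)=b_\alpha(\sigma+\beta)\psi,
\]
depends holomorphically on small complex $(\alpha,\beta)$.

Apply Lemma~\ref{lem:div} on $\cX$, with $T=E_0$ and with the evaluation map $f\mapsto f(\sigma)$ as source. We obtain operators $\gamma$ and $Q(\sigma)$ that do not depend on $(\alpha,\beta)$. The proof of \eqref{eq:XQ} applies to this $Q$.

Let $H(\lambda)\psi=E\psi$, with $\alpha$ and $\beta$ real and small. Part (c) of the lemma applies to the vector $F\psi$ and to $w_t=e^{-itE_0}(Y_\alpha\psi)(\cdot+\beta)$. The required weak convergence follows from the Riemann-Lebesgue lemma. We obtain
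\begin{equation}\label{eq:exact}
\gamma F\psi=0,\qquad (Y_\alpha\psi)(\sigma)=Q(\sigma-\beta)F\psi\quad\text{for a.e. }\sigma\in J_2 .
\end{equation}

\noindent{\bf Case 1: Shell channels.} For $\ell\in e_m^{-1}(J_1)$, set
\[
(\bC\psi)(\ell)=\big\<\Phi_m(\ell+\bar\alpha),\widehat{\zeta_1\A^j\psi}(\ell)\big\>_\F-Q\big(e_m(\ell+\alpha)-\beta\big)F\psi .
\]
This is holomorphic in $(\alpha,\beta)$, with values in $L^2(e_m^{-1}(J_1);\cM)$. Property (A) follows from \eqref{eq:exact}, and (B) follows from \eqref{eq:XQ}.

\smallskip
\noindent{\bf Case 2: Boson channels.} Let $P_0$ be the orthogonal projection of $\cX$ onto $\ker\gamma$. For $\sigma\in J_1$, set
\[
(\bC\psi)(\sigma)=(\A\psi)(\sigma)-e^{-i\alpha s}Q(\sigma-\beta)P_0F\psi .
\]
Again (A) and (B) follow from \eqref{eq:exact} and \eqref{eq:XQ}. For holomorphy, it suffices to find $c>0$ such that
\begin{equation}\label{eq:exp}
\|e^{c|s|}Q(\sigma)f\|\lesssim\|f\|_\cX\qquad\text{for }f\in\ker\gamma,\ \sigma\in\DD_2 .
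\end{equation}
Let $\|f\|_\cX=1$. By part (b) of Lemma~\ref{lem:div}, $Q(\sigma)f=(E_0-H_1-\sigma)^{-1}f(\sigma)$ for non-real $\sigma$. We use the argument of Combes-Thomas \cite{CT}. For real $\alpha$,
\[
e^{-i\alpha s}Q(\sigma)f=\big(E_0-e^{-i\alpha s}H_1e^{i\alpha s}-\sigma\big)^{-1}e^{-i\alpha s}f(\sigma).
\]
The difference $e^{-i\alpha s}H_1e^{i\alpha s}-H_1$ is a polynomial in $\alpha$ with $H_1$-bounded coefficients. Also $\|e^{|s|/8}f(\sigma)\|\lesssim1$ on $\DD_3$. So, for $|\mathrm{Im}\,\sigma|\geq\delta$, the right side extends boundedly and holomorphically to a fixed complex neighborhood of $\alpha=0$. Hence, for some $c_1>0$,
\[
\|1_{|s|>R}\,Q(\sigma)f\|\lesssim e^{-c_1R}\qquad\text{for }\sigma\in\DD_3,\ |\mathrm{Im}\,\sigma|\geq\delta .
\]
On all of $\DD_3$, the left side is uniformly bounded and its logarithm is subharmonic. The two-constants theorem gives the bound $Ce^{-c_2R}$ on $\DD_2$, with $c_2>0$. This proves \eqref{eq:exp} for $c<c_2$.\qed

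\section{Proofs of the main theorems}\label{sec:main}
Both proofs use the same construction. Let $E_0\notin\cT$, and take $I$ and $\mathcal C$ from Proposition~\ref{prop:tight}. Let $\psi\in\Ran1_I(H_\tau)$. Fix $g\in C_c^\infty((1,2))$ with $\|g\|_{L^2}=1$, and put
\begin{equation}\label{eq:u}
u_\nu(t)=\nu^{-1/2}g(t/\nu)\psi_t,\qquad u_\nu\in\F\otimes\cV\otimes L^2(\R_t).
\end{equation}
We let $S$ act trivially on $L^2(\R_t)$. Then $\|u_\nu\|=\|\psi\|$ and $(H_\tau-i\partial_t)u_\nu\to0$.

Let $\bE$ be obtained by applying to $i\partial_t$ the nearest point map onto $I$. On $\Ran1_I(H_\tau)$ we have $|H_\tau-\bE|\leq|H_\tau-i\partial_t|$. So $u_\nu$ is a quasimode of $H_\tau-\bE$. By Proposition~\ref{prop:channel}, it is confined in each channel for which $Y^+\psi=0$. If this holds for all channels of $\mathcal C$, then $u_\nu$ is tight in $\F$ by Proposition~\ref{prop:tight}. This means that
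\begin{equation}\label{eq:mean}
\lim_{l\to\infty}\liminf_{\nu\to\infty}\int|g(t)|^2\,\|p_l\psi_{\nu t}\|^2\,dt=\|\psi\|^2 .
\end{equation}
From now on, we choose the finite rank projections $p_l\uparrow1$ on $\F$ to commute with $N$ and with the action of $K$.

\subsection{Proof of Theorem~\ref{thm:spec}}
Let $\cZ_*=\cZ\cup\cT$. This set is closed, and it is countable by Proposition~\ref{prop:count}. Part (1) holds by the definition of regular energies.

For (2), let $\tau$ be the right regular representation and let $E_0\notin\cZ_*$. Add to $\mathcal C$ the shell channels of order $0$ centered at $E_0$, and shrink $I$ as needed. Let $\psi\in\Ran1_I(H_\tau)$ lie in the singular subspace. By \eqref{eq:sing}, the sequence \eqref{eq:u} is confined in all these channels, and it is tight in $\F$. By \eqref{eq:transfer} and Lemma~\ref{lem:half}, it tends to zero. Thus $\psi=0$. Since $\cZ_*$ is countable, $H$ has no singular continuous spectrum.

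Finally, suppose that the singular continuous subspace of $H(\lambda)$ is nonzero. Since $\cT$ is countable, this subspace contains a nonzero $\psi\in\Ran1_I(H(\lambda))$ for some $E_0\notin\cT$. Then \eqref{eq:mean} holds by \eqref{eq:sing}. This contradicts the RAGE theorem \cite{RS}, by which the time mean of $\|p\psi_t\|^2$ vanishes when $p$ is compact and $\psi$ has a continuous spectral measure.\qed

\subsection{Proof of Theorem~\ref{thm:AC}}
We treat $t\to+\infty$; the other direction is the same. We identify $H$ with $H_\tau$ for the right regular representation, so that $p_l$ acts on $\cH$ in the comoving frame \eqref{eq:LLP}.

On $\cH^\pi$, the range of $p_l$ is $(V_\pi^*\otimes p_l\F)^K$. This space is finite dimensional, because each $K$-type has finite multiplicity in $\pi$ by Harish-Chandra's theorem \cite{Kn}. Orbits in $\cH_{pp}(H^\pi)$ are precompact, and the RAGE theorem applies on the orthogonal complement. Dominated convergence therefore gives
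\begin{align}
&\lim_{l\to\infty}\sup_t\|(1-p_l)\psi_t\|=0&&\text{for }\psi\in\cH_b,\label{eq:R1}\\
&\lim_{T\to\infty}\frac1T\int_0^T\|p_l\psi_t\|^2dt=0&&\text{for }\psi\perp\cH_b\text{ and all }l.\label{eq:R2}
\end{align}

\noindent{\bf Step 1: The wave operator.}
This step follows the standard construction \cite{HK,DG}. Let $a^\#$ stand for $a$ or $a^*$, and put $a_t^\#(h)=e^{itH}a^\#(h_t)e^{-itH}$. Then
\[
\partial_ta_t^*(h)=ie^{itH}\<v_x,h_t\>e^{-itH},
\]
and the function $\<v_x,h_t\>$ of $x$ commutes with all field operators. By \eqref{eq:decay} and \eqref{eq:number}, every monomial in the $a_t^\#(h)$ converges strongly on $\mathcal D$. This holds first for $h\in\h_0$, and then for all $h\in\h$ by density.

The limits satisfy $e^{itH}a_+^\#(h)e^{-itH}=a_+^\#(e^{it\omega}h)$. So, for $h\in\h_0$, they map $\mathcal D$ into itself, and $a_+(h)$ lowers the energy by at least $\kappa$. Pairing with vectors of $\mathcal D$ shows that the limit of a monomial is the product of the limits. In particular, the canonical commutation relations hold on $\mathcal D$.

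In the comoving frame, $a(h_t)$ acts as $a(U(x)^{-1}h_t)$. By \eqref{eq:decay}, $U(x)^{-1}h_t\to0$ weakly, uniformly in $x$. Hence $\|a(h_t)p_l\|\to0$. For $\psi\in\cH_b\cap\mathcal D$, \eqref{eq:R1} and interpolation with \eqref{eq:number} give $\sup_t\|N^{1/2}(1-p_l)\psi_t\|\to0$ as $l\to\infty$. So $a_+(h)\psi=0$. The commutation relations now show that $W^+$ is a well-defined isometry, and it has the stated intertwining property.

\smallskip
\noindent{\bf Step 2: Reduction to an asymptotic vacuum.}
Suppose that $\mathcal K=(\Ran W^+)^\perp$ is nonzero. This space reduces $H$ and is orthogonal to $\cH_b$. For $h\in\h_0$, the operator $a_+(h)$ maps $\mathcal K\cap\mathcal D$ into $\mathcal K$. So it annihilates every vector of $\mathcal K$ whose energy is within $\kappa/2$ of the bottom of the spectrum of $H|_{\mathcal K}$.

The eigenvectors of $H$ belong to $\cH_b$, so $H|_{\mathcal K}$ has no eigenvalues. Since $\cT$ is countable, we can find $E_0\notin\cT$ and a nonzero vector $\psi\in\mathcal K\cap\Ran1_I(H)$ with $a_+(h)\psi=0$ for all $h\in\h_0$. Testing against product vectors in $\cH\otimes\h^{\otimes j}$, and then passing to the comoving frame, we get
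\begin{equation}\label{eq:vac}
e^{it(H_{\tau_j}+\omega^{(j)})}\A^j\psi_t\to0\quad\text{weakly, for all }j\geq1 .
\end{equation}

\noindent{\bf Step 3: All channel amplitudes vanish.}
In a boson channel, \eqref{eq:vac} with $j=1$ gives $Y^+\psi=0$.

Consider a shell channel of order $j\geq1$. Let $f\in C_c^\infty(e_m^{-1}(J_8);\cM)$, and define $\Psi$ by $\hat\Psi(\ell)=\Phi_m(\ell)\otimes f(\ell)$. Then
\begin{equation}\label{eq:pair}
\int\big\<f(\ell),(Y^+\psi)(e_m(\ell))\big\>\,d\ell
=\lim_{t\to\infty}\big\<e^{itH_{\tau_j}}\zeta_1e^{-itH_\infty}\Psi,\ e^{it(H_{\tau_j}+\omega^{(j)})}\A^j\psi_t\big\>.
\end{equation}
By \eqref{eq:V}, the time derivative of the first vector on the right has norm $\|V_1^*e^{-itH_\infty}\Psi\|$. Each term of $V_1^*e^{-itH_\infty}\Psi$ is an exponentially decaying function of $s$ times a Fourier integral with phase $s\ell-te_m(\ell)$ and a smooth, compactly supported amplitude. Since $e_m'\neq0$, two integrations by parts show that this norm is $O(t^{-2})$. So the first vector converges strongly, and \eqref{eq:vac} shows that \eqref{eq:pair} vanishes. Thus $Y^+\psi=0$.

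We have shown that $Y^+\psi=0$ in every channel of $\mathcal C$, so \eqref{eq:mean} holds. But $\psi\perp\cH_b$, and by \eqref{eq:R2} the left side of \eqref{eq:mean} is zero. Hence $\psi=0$, a contradiction. Therefore $W^+$ is onto.\qed

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 2 (1975), 151--218.
\bibitem{Am} Z. Ammari, Asymptotic completeness for a renormalized nonrelativistic Hamiltonian in quantum field theory: the Nelson model, \emph{Math. Phys. Anal. Geom.} 3 (2000), 217--285.
\bibitem{CT} J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} 34 (1973), 251--270.
\bibitem{DG} J. Derezi\'nski and C. G\'erard, Asymptotic completeness in quantum field theory. Massive Pauli-Fierz Hamiltonians, \emph{Rev. Math. Phys.} 11 (1999), 383--450.
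\bibitem{DM} W. Dybalski and J. S. M\o ller, The translation invariant massive Nelson model: III. Asymptotic completeness below the two-boson threshold, \emph{Ann. Henri Poincar\'e} 16 (2015); arXiv:1210.6645.
\bibitem{EMR} M. Engelmann, J. S. M\o ller and M. G. Rasmussen, Local spectral deformation, \emph{Ann. Inst. Fourier} 68 (2018); arXiv:1508.03474.
\bibitem{Fr} J. Fr\"ohlich, On the infrared problem in a model of scalar electrons and massless, scalar bosons, \emph{Ann. Inst. H. Poincar\'e A} 19 (1973), 1--103.
\bibitem{FGS1} J. Fr\"ohlich, M. Griesemer and B. Schlein, Asymptotic completeness for Rayleigh scattering, \emph{Ann. Henri Poincar\'e} 3 (2002), 107--170.
\bibitem{FGS2} J. Fr\"ohlich, M. Griesemer and B. Schlein, Asymptotic completeness for Compton scattering, \emph{Comm. Math. Phys.} 252 (2004), 415--476.
\bibitem{GHPS} C. G\'erard, F. Hiroshima, A. Panati and A. Suzuki, Infrared problem for the Nelson model on static space-times, \emph{Comm. Math. Phys.} 308 (2011); arXiv:1004.5204.
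\bibitem{GMR} C. G\'erard, J. S. M\o ller and M. G. Rasmussen, Asymptotic completeness in quantum field theory: translation invariant Nelson type models restricted to the vacuum and one-particle sectors, \emph{Lett. Math. Phys.} 95 (2011); arXiv:1503.02166.
\bibitem{HK} R. H\o egh-Krohn, Asymptotic fields in some models of quantum field theory. I, \emph{J. Math. Phys.} 9 (1968), 2075--2080.
\bibitem{Kn} A. W. Knapp, \emph{Representation Theory of Semisimple Groups}, Princeton University Press, 1986.
\bibitem{KL} J. Kruse and J. Lampart, The Nelson model on static spacetimes, arXiv:2109.00230.
\bibitem{KS} R. A. Kunze and E. M. Stein, Uniformly bounded representations and harmonic analysis of the $2\times2$ real unimodular group, \emph{Amer. J. Math.} 82 (1960), 1--62.
\bibitem{LLP} T. D. Lee, F. E. Low and D. Pines, The motion of slow electrons in a polar crystal, \emph{Phys. Rev.} 90 (1953), 297--302.
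\bibitem{MR} J. S. M\o ller and M. G. Rasmussen, The translation invariant massive Nelson model: II. The continuous spectrum below the two-boson threshold, \emph{Ann. Henri Poincar\'e} 14 (2013); arXiv:1207.6729.
\bibitem{Ne} E. Nelson, Interaction of nonrelativistic particles with a quantized scalar field, \emph{J. Math. Phys.} 5 (1964), 1190--1197.
\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press, 1979.
\bibitem{Wi} E. N. Wilson, Uniformly bounded representations for the Lorentz groups, \emph{Trans. Amer. Math. Soc.} 166 (1972), 431--438.
\bibitem{Ya} S. B. Yakubovich, \emph{Index Transforms}, World Scientific, 1996.
\end{thebibliography}

\end{document}
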